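# Links–Gould invariants, Heegaard diagrams, and the conjectures of Geer–Patureau-Mirand and Gukov–Manolescu

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Geer and Patureau-Mirand that the multivariable $\mathfrak{sl}(N-1|1)$ invariant specializes to the $N$-th ADO invariant, for all $N$ and all links. We then compute the $\mathfrak{sl}(m|1)$ invariant of a knot from an arbitrary Heegaard diagram, as a sum of $\mathfrak{sl}_m$ webs. For a fibered knot this formula can be continued to negative $m$. This proves that the Gukov–Manolescu series exists for every fibered knot. It also gives the conjectured HOMFLY-PT deformation of that series and its conjectured relation to the ADO invariants.

## 1. Results

Let $L=L_1\cup\dots\cup L_\ell$ be an oriented link. Color $L_i$ by the $2^m$-dimensional $U_q(\mathfrak{sl}(m|1))$-module of highest weight $(0,\dots,0,s_i)$, and put $q_i=q^{s_i}$. This gives the invariant $M^0_{\mathfrak{sl}(m|1)}(L)(q,q_1,\dots,q_\ell)$ of [GP, GP2]. Divide it by its value on the unknot colored like $L_1$. We write the result as $LG_m(L;\mathbf x,Q)$, where
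$$Q=q^{-2},\qquad x_i^{1/2}=q_i^{-1}.$$
For a knot this is the Links–Gould polynomial $LG^{m,1}$. The invariant $LG_1$, defined using $\mathfrak{gl}(1|1)$, is the normalized Conway function. It does not depend on $Q$, and for a knot it is the Alexander polynomial $\Delta_K(x)$. We set $LG_0=1$.

For $\xi=e^{i\pi/N}$, let $ADO_N(L;\mathbf x)$ be the Akutsu–Deguchi–Ohtsuki invariant with highest weights $a_i$, as in [GP, Definition 4.1]. We normalize it by the unknot in the same way, and put $x_i^{1/2}=\xi^{-a_i}$.

**Theorem A.** *Let $L$ be any link.*

1. *For every $N\ge2$, $\ LG_{N-1}(L;\mathbf x,\xi^2)=ADO_N(L;\mathbf x)$.*
2. *If $\zeta$ is a primitive $N$-th root of unity, $N\geq 1$, and $m\ge0$, then*
$$LG_{m+N}(L;\mathbf x,\zeta)=LG_1(L;x_1^N,\dots,x_\ell^N)\,LG_m(L;\mathbf x,\zeta).$$

Part 1 is Conjecture 4.7 of [GP]. It identifies $M^0_{\mathfrak{sl}(N-1|1)}(\bar\xi,\xi^{a_1},\dots,\xi^{a_\ell})$ with the ADO invariant, after normalization. The conjecture is printed with $\xi$ as the first argument; the conventions require $\bar\xi$, as in [GP, Theorem 5].

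Apart from the classical case $N=2$, part 1 was known for Kashaev's specialization [GP, Theorem 5], and for $N=3$ with equal colors [Ta, G+]. Part 2 was known for $m=0$ [DIL, GP] and, with equal colors, for $N=1$ [KP]. Related factorizations appear in [MW, KM].

**Theorem B.** *Let $\mathcal H$ be any doubly pointed Heegaard diagram of a knot $K\subset S^3$, and let $m\ge2$. Up to a sign and a monomial, $LG_m(K;q^{m-1}t,q^{-2})$ equals the sum of $\mathfrak{sl}_m$ web evaluations $Z_m(\mathcal H)$ defined in (5.2).*

For $m=2$ and planar knot diagrams, a sum over Kauffman states of multiplicity two, due to Ballinger, was identified with $LG_2$ in [CHKT]. Our sum is modeled on Kuperberg's invariant [Ku], with weights adapted from Lipshitz's index formula [Li].

Our main application concerns the large-color expansion. For $M\ge2$, let $H_r(M;Q)$ be the zero-framed, unknot-normalized $U_{Q^{1/2}}(\mathfrak{sl}_M)$ invariant of $K$ in the $r$-th symmetric power. The *Melvin–Morton–Rozansky (MMR) expansion* is the unique series $\sum_k R_k(x)\hbar^k$, with each $R_k$ rational and regular at $x=1$, whose value at $x=e^{(r+M)\hbar}$ is $H_r(M;e^\hbar)$ for all $r$. For $M=2$ its existence is Rozansky's theorem [Ro]. Section 4 gives it for all $M$.

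**Theorem C.** *Let $K\subset S^3$ be a fibered knot of genus $g$, and let $\varepsilon=\pm1$ be the leading coefficient of $\Delta_K$. There are $\nu\in\mathbb Z$ and $f_j\in\mathbb Q(Q)[A^{\pm1}]$, with $f_0=1$, such that the series*
$$F_m(x,Q)=(\varepsilon x^{-g})^m\,Q^{\nu\binom m2}\sum_{j\ge0}f_j(Q^m,Q)\,x^j\qquad(m\in\mathbb Z)$$
*have the following properties.*

1. *Every coefficient of every $F_m$ lies in $\mathbb Z[Q^{\pm1}]$.*
2. *$F_m=LG_m(K)$ for $m\ge0$.*
3. *For $M\ge2$, $F_{1-M}(x,e^\hbar)$ is the $\mathfrak{sl}_M$ MMR expansion of $K$, expanded at $x=0$.*
4. *At a primitive $N$-th root of unity $\zeta$, $F_{m+N}(x,\zeta)=\Delta_K(x^N)F_m(x,\zeta)$ for all $m\in\mathbb Z$. In particular,*
$$F_{-1}(x,\xi^2)=ADO_N(K;x)/\Delta_K(x^N).$$

Thus $F_K(X,Q)=(X^{1/2}-X^{-1/2})F_{-1}(QX,Q)$ is an integral series that resums the MMR expansion of the colored Jones polynomial. Its existence is the Gukov–Manolescu conjecture [GM, Conjecture 1.5] for fibered knots, in the Laurent polynomial form conjectured by Park (see [P2]).

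This was known for "nice" knots, those with a convergent inverted state sum. They include homogeneous braid knots [P1] and fibered knots up to 12 crossings [OSSS]; see [PS] for a recent account. For arbitrary fibered knots, the leading ADO coefficient was known [LV], and candidate series had been defined by counting flow loops [CEL, P2].

For fibered knots, Theorem C also supplies the three-variable series interpolating all ranks that was predicted in [E+], and proves the ADO relation conjectured in [GH+]. We do not treat non-fibered knots, and we do not show that every fibered knot is nice.

## 2. A planar model for the braiding

We treat both invariants at once, through a braided Hopf algebra, in the spirit of [GK]. In the ADO case put $m=N-1$, $q=\xi^{-1}$ and $Q=\xi^2$.

### 2.1 The Hopf algebra

Use the coproduct $F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i$, so that the $R$-matrix has raising operators in its first leg. Let $\mathcal C$ be the category of weight supermodules over the Levi subalgebra, with braiding $\psi$. The Levi subalgebra is $U_q(\mathfrak{gl}_m)$ in the Links–Gould case and the Cartan subalgebra in the ADO case.

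Exactly one lowering generator $F$ lies outside the Levi subalgebra. Under the adjoint action it is a highest weight vector of an object $V\in\mathcal C$. Its coproduct says that $F$, and hence all of $V$, acts on tensor products by the Leibniz rule twisted by $\psi$. So $V$ generates a graded Hopf algebra $B=\bigoplus_{k=0}^mB_k$ in $\mathcal C$, which acts on tensor products through its coproduct $\Delta$ and $\psi$. Explicitly:

* **Links–Gould.** $V$ is purely odd of dimension $m$, and $\psi$ has eigenvalues $-1$ and $Q$ on $V\otimes V$. The algebra $B$ is the quantum exterior algebra, with basis $e_I$ for $I\subset\{1,\dots,m\}$. For disjoint $I,J$,
$$e_Ie_J=(-q)^{-\mathrm{inv}(I,J)}e_{I\cup J},\qquad \Delta e_U=\sum_{I\sqcup J=U}(-q)^{-\mathrm{inv}(I,J)}e_I\otimes e_J.\tag{2.1}$$
Here $\mathrm{inv}(I,J)$ counts the pairs $(i,j)\in I\times J$ with $i>j$. All other products vanish.
* **ADO.** $B=\mathbb C[F]/(F^N)$, and $\psi(F\otimes F)=Q\,F\otimes F$.

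Write $\mu$ for the product, $S$ for the antipode, $\Delta h=h'\otimes h''$, and $\Delta_{a,b}$ for the component $B_{a+b}\to B_a\otimes B_b$. In both cases
$$\mu\Delta_{a,b}=\binom{a+b}{a}_Q,\qquad S|_{B_k}=(-1)^kQ^{\binom k2}.\tag{2.2}$$
The second identity follows from the first by the $Q$-binomial theorem. We call $Y_{a,b}=q^{ab}\Delta_{a,b}$ a *split*, and write $Y$ also for iterated splits.

The coloring module with parameter $x$ is $B\otimes\mathbb Cv$, where $v$ is a highest weight vector. The double braiding of $B_k$ with $v$ is $x^k$. The inverse pivotal element acts as $x^{-m/2}\phi$, where $\phi$ is the automorphism of $B$ given by $\phi(e_i)=Q^{1-i}e_i$, respectively $\phi(F)=QF$.

### 2.2 The trace formula

Identify a tensor product of coloring modules with $B^{\otimes n}$ by moving the vectors $v$ to the right with $\psi$. On two factors, $h\in B$ then acts by
$$h\cdot(y_1\otimes y_2)=h'y_1\otimes x_1^{\deg}(h'')\,y_2,$$
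where $h''$ is braided past $y_1$. Let $R$ be the braiding of the full quantum group, divided by its value on the two highest weight vectors. It is $B$-linear. Since raising operators kill $v$,
$$R(1\otimes y)=y\otimes1.$$
These two properties determine $R$, because $1\otimes B$ generates $B\otimes B$.

Present $L$ as the closure of an $n$-strand braid $\sigma$ whose last strand belongs to $L_1$. Closing the first $n-1$ strands to the left gives a scalar endomorphism of the last module. So the normalized invariant is
$$u_\sigma^{\,m}\ \mathrm{str}\big(\phi^{\otimes n}P\,R(\sigma)\big),\tag{2.3}$$
where $P$ is the projection onto $B^{\otimes(n-1)}\otimes B_0$. The monomial $u_\sigma$ has a factor $x^{-1/2}$ for each closed strand. The framing corrections of [GP, §1.2 and Definition 4.1] give it a further factor $(xx')^{\mp1/4}$ for each crossing of sign $\pm$ with colors $x,x'$. It does not depend on $m$ and is the same in both cases.

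### 2.3 Change of coordinates

In this subsection $x_i$ is the parameter of the $i$-th strand. Put $S_x=x^{\deg}S$, and define
$$\Phi(y_1\otimes\dots\otimes y_n)=y_1'\otimes S_{x_1}(y_1'')y_2'\otimes\dots\otimes S_{x_{n-1}}(y_{n-1}'')y_n,$$
$$T_x(u_0\otimes u\otimes u_2)=u_0u'\otimes S_x(u'')\otimes x^{\deg}(u''')\,u_2 .$$
Neither formula involves $\psi$. We call the output factors of $\Phi$ *columns* $0,\dots,n-1$. Column $i$ lies immediately to the left of strand $i+1$.

**Lemma 2.1.** *The map $\Phi$ is invertible. It turns the action of $B$ into left multiplication on column $0$. It turns $R$ on strands $i,i+1$ into $T_{x_{i+1}}$ on columns $i-1,i,i+1$. When $i=n-1$, the counit is applied to the third factor.*

*Proof.* $\Phi$ is a composite of maps $y\otimes z\mapsto y'\otimes S_x(y'')z$. Such a map has inverse $y\otimes z\mapsto y'\otimes x^{\deg}(y'')z$.

Put $\iota_x(y)=y'\otimes S_x(y'')$. Let $*$ concatenate two tensors, multiplying the last factor of the first by the first factor of the second. Set
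$$\tilde\Phi(y_1\otimes\dots\otimes y_n)=\iota_{x_1}(y_1)*\dots*\iota_{x_n}(y_n)\in B^{\otimes(n+1)}.$$
Let $B$ act on the target by
$$h\triangleright(u_0\otimes\dots\otimes u_n)=h'u_0\otimes\dots\otimes u_nS_{x_1\cdots x_n}(h''),$$
with $h''$ braided across all the $u_i$.

The map $\iota_x$ is $B$-linear, by the bialgebra axiom and $S\mu=\mu\psi(S\otimes S)$. The product $*$ is $B$-linear by the antipode axiom. Hence $\tilde\Phi$ is $B$-linear. So is $T_x$, since it is a morphism of $\mathcal C$ that commutes with multiplication at the two outer ends.

For $n=2$ it therefore suffices to check $T_{x_2}\tilde\Phi=\tilde\Phi R$ on $1\otimes y$. The antipode axiom gives
$$T_{x_2}\big(1\otimes y'\otimes S_{x_2}y''\big)=y'\otimes S_{x_2}y''\otimes1=\iota_{x_2}(y)*\iota_{x_1}(1),$$
as required. The case of general $n$ follows because $T_x$ commutes with multiplication at its ends. Finally, apply the counit to the last factor. ∎

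On $u\in B_k$, the maps $T_x^{\pm1}$ are sums over $a+b+c=k$. Each term applies $Y:B_k\to B_a\otimes B_b\otimes B_c$ and multiplies the outer parts into the neighboring columns. Its coefficient is
$$(-1)^b\,x^{(c-a)/2}\Big(x^{(b+k)/2}\,q^{\,b+(a^2+c^2-b^2-k^2)/2}\Big)^{\pm1}.\tag{2.4}$$
For $T_x$ this follows from (2.2). For the inverse, factor $T_x$ into four steps: move a part of $u$ to the left, apply $x^{\deg}$, move a part to the right, apply $S$. Each move is inverted by inserting $S$ on the moved part. So the coefficient of $\Delta_{a,b,c}$ in $T_x^{-1}$ is $(-1)^bx^{-a-b}Q^{\binom a2+\binom c2-\binom k2}$, which gives (2.4).

In particular, $PR(\sigma)$ is a fixed planar composite of products, coproducts, units, counits and the maps $S^{\pm1}$ and $x^{\pm\deg}$. We use this composite to define $PR(\sigma)$ for any graded Hopf algebra in $\mathcal C$.

## 3. Proof of Theorem A

Specialize $q$ and the $x_i$ to nonzero complex numbers.

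**Lemma 3.1.** *Let $B$ be a finite-dimensional connected graded Hopf algebra in a braided category of super vector spaces, and suppose it satisfies (2.2). Let $\phi$ be a diagonalizable graded Hopf automorphism. Then $\mathrm{str}(\phi^{\otimes n}PR(\sigma))$ depends on $(B,\phi)$ only through*
$$\chi(z)=\sum_k\mathrm{str}(\phi|B_k)\,z^k.$$

*Proof.* By [Br, Theorem 1], the $q$-Schur category is generated by merges, splits and crossings. The relations are associativity, coassociativity, the bigon relation $\mu Y_{a,b}=q^{ab}\binom{a+b}a_Q$, and a merge–split relation. The last one writes $Y_{c,d}\,\mu_{a,b}$ as a sum of diagrams with outer strands $s,t$ and crossing inner strands $i,j$, with coefficients $q^{st}$.

Send the generators to $\mu$, $Y_{a,b}$ and $q^{ab}\psi$. The first three relations clearly hold. The merge–split relation is the bialgebra axiom, since $cd=(s+j)(i+t)=si+jt+ij+st$.

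Thus the degree $d$ part of $B^{\otimes n}$ is a module over the $q$-Schur algebra $S_q(n,d)$, with weight spaces $B_{k_1}\otimes\dots\otimes B_{k_n}$. By Lemma 2.1 and (2.2), $PR(\sigma)$ acts through an element of this algebra that does not depend on $B$.

Traces are additive on composition factors. The simple $S_q(n,d)$-modules have distinct highest weights, so their characters are linearly independent. Hence there is a linear functional $\tau_\sigma$ on symmetric polynomials in $z_1,\dots,z_n$ that sends the character of any module to the trace of $PR(\sigma)$ on it.

The joint eigenspaces of $\phi^{\otimes n}$ and parity are submodules, since merges and splits generate the category [Br, Theorem 2]. Summing over them gives
$$\mathrm{str}(\phi^{\otimes n}PR(\sigma))=\tau_\sigma\big(\chi(z_1)\cdots\chi(z_n)\big).\qquad∎$$

Let $Q$ be a primitive $N$-th root of unity. For $LG_m$ we have $\chi_m(z)=\prod_{i=0}^{m-1}(1-Q^{-i}z)$. Therefore
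$$\chi_{N-1}(z)=\frac{1-z^N}{1-Qz}=\sum_{k=0}^{N-1}Q^kz^k .$$
This is $\chi$ for the ADO algebra. Lemma 3.1 and (2.3) prove part 1.

For part 2, let $B$ be the algebra for $LG_m$. Put $B'=B\otimes\Lambda(\eta)$, where $\eta$ is an odd primitive element of degree $N$ that spans a trivial module and is fixed by $\phi$. On $B_k\eta$,
$$\mu\Delta_{a,k+N-a}=\binom ka_Q+\binom k{a-N}_Q=\binom{k+N}a_Q$$
by the $Q$-Lucas theorem. So $B'$ satisfies (2.2). Its function $\chi$ is $(1-z^N)\chi_m=\chi_{m+N}$, so $B'$ computes the supertrace for $LG_{m+N}$.

All structure maps of $B'$ are tensor products. Hence this supertrace is the product of those for $B$ and for $\Lambda(\eta)$. The latter is the $m=1$ supertrace with each $x_i$ replaced by $x_i^N$. Since $u_\sigma^{m+N}=u_\sigma^m\,u_\sigma(\mathbf x^N)$, part 2 follows. ∎

## 4. Perturbative continuation in $m$

From now on $K$ is a knot and $q$ is generic.

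**Proposition 4.1.** *There are $C_s\in(Q-1)^{\lceil s/2\rceil}\,\mathbb Z[x^{\pm1},Q^{\pm1}]$, with $C_0=1$ and $C_1=0$, such that for all $m\ge0$*
$$LG_m(K)=\sum_{s\ge0}\binom ms\,C_s\,\Delta_K^{\,m-s}.\tag{4.1}$$

*Proof.* Expand (2.3) in the basis $e_I$. A term labels each wire of the planar composite by a subset of $\{1,\dots,m\}$. The wires that contain a given index $i$ form a term $\omega_i$ of the sum for $m=1$, and the $\omega_i$ can be chosen independently. Let $w(\omega)$ be the $m=1$ weight, including $u_\sigma$, which for a knot is an integer power of $x$. Then $\sum_\omega w(\omega)=\Delta_K$.

The remaining factors come from (2.1), from $Q^{\pm\binom k2}$ and from $\phi$. Each is a product over pairs $i<j$ of factors that depend only on $(\omega_i,\omega_j)$. The factors $(-q)^{-1}$ record interchanges of the letters $i$ and $j$, and in a trace there is an even number of these. Hence, for an integer-valued function $E$ independent of $m$,
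$$LG_m=\sum_{\omega_1,\dots,\omega_m}\ \prod_iw(\omega_i)\prod_{i<j}Q^{E(\omega_i,\omega_j)}.$$
Write $Q^E=1+(Q^E-1)$ and expand as a sum over graphs on $\{1,\dots,m\}$. Each isolated vertex contributes $\Delta_K$. Let $C_s$ be the sum over graphs on $s$ ordered vertices with no isolated vertex. Such a graph has at least $s/2$ edges, which gives the divisibility. ∎

With $Q=e^\hbar$, formula (4.1) defines a series $\widehat{LG}_m\in\mathbb Q[x^{\pm1},\Delta_K^{-1}][[\hbar]]$ for every $m\in\mathbb Z$. Each $\hbar$-coefficient is $\Delta_K^m$ times a polynomial in $m$.

**Proposition 4.2.** *For $M\ge2$, $\widehat{LG}_{1-M}$ is the $\mathfrak{sl}_M$ MMR expansion.*

*Proof.* $H_r(M;Q)$ is a specialization of the reduced colored HOMFLY-PT invariant, which is a Laurent polynomial [Mo]. This defines it for all $M\in\mathbb Z$.

Its Taylor coefficients in $\hbar$ are polynomials in $(r,M)$. Indeed, for $M\ge2$ the Kontsevich integral expresses them through $\mathfrak{gl}_M$ weight systems. On the $r$-th symmetric power these are polynomials in $(r,M)$, as one sees by normal ordering the operators $z_i\partial/\partial z_j$. For fixed $r$ the Taylor coefficients are polynomial in $M\in\mathbb Z$, so the same polynomials work for all $M$.

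For $r\ge m\ge2$, the $r$-th exterior power of $\mathbb C^{m|1}$ is the coloring module with $s_1=r+1-m$. The HOMFLY-PT specialization and the row–column duality [GP, Propositions 3.4 and 4.4] give
$$H_r(1-m;Q)=LG_m(K;Q^{r+1-m},Q).$$
Since $\Delta_K(1)=1$, the Taylor coefficients of $\widehat{LG}_m$ at $x=e^{(r+1-m)\hbar}$ are also polynomials in $(r,m)$. So the identity extends to all $r\ge0$ and $m\in\mathbb Z$. Take $m=1-M$. ∎

## 5. A state sum on Heegaard diagrams

### 5.1 Webs

Let $m\ge2$ and $[k]=(q^k-q^{-k})/(q-q^{-1})$. Put
$$\kappa=q^{(m-1)/m},\qquad \rho=q^{-(m+1)/m},\qquad\theta_k=\rho^{-k(m-k)}.$$
Regard $B$ as an object of the ribbon category $\mathcal C_0$ of $U_q(\mathfrak{sl}_m)$-supermodules. On $B_a\otimes B_b$, the map $\psi$ is $\kappa^{-ab}$ times the braiding of $\mathcal C_0$. The map $\phi$ is $q^{(m-1)\deg}$ times the inverse pivotal element of $\mathcal C_0$. Let $\mathbf e=e_1\cdots e_m$, and let $\int$ take the coefficient of $\mathbf e$.

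A *web* is an oriented ribbon graph in $S^3$ whose edges run from sources to sinks. The edges carry labels $k\ge0$ that sum to $m$ at each vertex. Its value $\langle\cdot\rangle$ is computed in $\mathcal C_0$, with $B_k$ on edges, $Y(\mathbf e)$ at sources and $\int\circ\,\mu$ at sinks.

Since $V$ is odd, the Koszul rule absorbs the usual rotation sign $(-1)^{m-1}$, and the vertices are cyclically invariant. They have parity $m$. We fix an order of the vertices, which affects only an overall sign. We use the following standard relations [Si, CKM].

* **(W1)** A $k$-edge equals $1/[k]!$ times $k$ parallel $1$-edges.
* **(W2)** A positive crossing of two adjacent $1$-edges at a vertex contributes $\rho$. A positive full twist in a $k$-edge contributes $\theta_k$.
* **(W3)** Merging $r$ parallel $1$-edges and splitting them again equals $q^{\binom r2}\sum_{\pi\in\mathfrak S_r}\kappa^{-\ell(\pi)}\pi$, where $\pi$ is drawn as a positive permutation braid. This sum vanishes for $r>m$.
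* **(W4)** A bivalent sink and a bivalent source joined by an $(m-k)$-edge equal $(-1)^k\mathrm{id}_{B_k}$.

To check the scalar in (W4), close up the diagram. The result is the balanced binomial coefficient $\int\mu Y_{k,m-k}(\mathbf e)$, and the quantum superdimension of $B_k$ is $(-1)^k$ times this.

### 5.2 Definition

Let $\mathcal H=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,z,w)$ be a doubly pointed Heegaard diagram of $K$ [OS1]. Thus $S^3=U_\alpha\cup_\Sigma U_\beta$, and the curves bound complete systems of compressing discs that miss $K$. The knot meets $\Sigma$ in $z$ and $w$, and meets each cut-open handlebody in an unknotted arc. Orient $\Sigma$ as $\partial U_\alpha$ and orient the curves. Let $\epsilon_p$ be the sign of $p\in\boldsymbol\alpha\cap\boldsymbol\beta$.

Form a ribbon graph $\Gamma\subset S^3\setminus K$ with a source in each $\alpha$-disc, a sink in each $\beta$-disc, and an edge through each point $p$. The ribbons lie flat in the discs. At $p$ the ribbon makes the quarter turn that takes the direction of $\alpha$ to the direction of $\beta$. This turn is right-handed exactly when $\epsilon_p=1$.

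A *state* $\mathbf k$ assigns integers $k_p\ge0$ to the intersection points, with sum $m$ along each curve. It gives a web $\Gamma_{\mathbf k}$. The difference of two states is a $1$-cycle in $\Gamma$. Define $\lambda$, up to an additive constant, by
$$\lambda(\mathbf k)-\lambda(\mathbf k')=\mathrm{lk}(\mathbf k-\mathbf k',K).$$

A *domain* $D$ is an integer combination of regions of $\Sigma\setminus(\boldsymbol\alpha\cup\boldsymbol\beta)$. Write $\partial D=\partial_\alpha D+\partial_\beta D$ and $\partial_0D=\partial\partial_\alpha D$. Let $n_p(D)$ be the mean multiplicity of $D$ around a point $p$, and put $n_{\mathbf k}=\sum k_pn_p$. The Euler measure $e(D)$ is additive. On a region it is the Euler characteristic minus a quarter of the number of corners.

The curves form a basis of $H_1(\Sigma)$. So for any two states there is a domain $D$ with $\partial_0D=\mathbf k'-\mathbf k$, unique up to multiples of $\Sigma$. Define $\delta$, up to an additive constant, by
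$$\delta(\mathbf k)-\delta(\mathbf k')=m\,e(D)+n_{\mathbf k+\mathbf k'}(D)-m\big(n_z(D)+n_w(D)\big).\tag{5.1}$$

The right side vanishes for $D=\Sigma$. Its additivity amounts to the identity $n_{\partial_0D_2}(D_1)=n_{\partial_0D_1}(D_2)$, due to Sarkar [Sa]. Indeed, summation by parts along $\boldsymbol\alpha$ on the left, and along $\boldsymbol\beta$ on the right, turns both sides into
$$-\sum_p\epsilon_p\,\overline{\partial_\alpha D_2}(p)\,\overline{\partial_\beta D_1}(p),$$
where a bar denotes the mean multiplicity on the two arcs at $p$. So $\delta$ is well defined, even if negative $k_p$ are allowed. Put
$$Z_m(\mathcal H)=\sum_{\mathbf k}t^{\lambda(\mathbf k)}\,\kappa^{\delta(\mathbf k)}\prod_p\epsilon_p^{k_p}\,\theta_{k_p}^{-\epsilon_p/4}\ \langle\Gamma_{\mathbf k}\rangle .\tag{5.2}$$

### 5.3 Invariance

**Proposition 5.1.** *Up to a sign and a monomial, $Z_m(\mathcal H)$ depends only on $K$.*

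*Proof.* Two diagrams of $K$ are related by isotopies and handleslides that avoid $z,w$, and by stabilizations and their inverses [OS1, §3]. We check these moves, and also a change of orientation of a curve.

**Orientation.** Reversing a curve multiplies $\prod\epsilon_p^{k_p}$ by $(-1)^m$. It reverses the orientation of the corresponding vertex and adds a half twist of sign $-\epsilon_p$ to each adjacent ribbon.

Suppose first that all these half twists are positive. Expand into $1$-edges and turn the vertex over. This removes the half twists of the individual strands, and leaves $\sum\binom{k_p}2$ positive and $\binom m2$ negative crossings. By (W2), the value is multiplied by
$$\rho^{\sum\binom{k_p}2-\binom m2}=\prod\theta_{k_p}^{1/2}.$$
A negative half twist differs from a positive one by a full twist. So in general the factor is $\prod\theta_{k_p}^{-\epsilon_p/2}$, and it cancels the change in $\prod\theta_{k_p}^{-\epsilon_p/4}$. We may now orient the curves as we please.

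**Stabilization.** The new point has label $m$ and adds a component of value $1$. If $D$ has multiplicity $s$ there, then $m\,e(D)$ changes by $-2ms$ and $n_{\mathbf k+\mathbf k'}(D)$ changes by $2ms$. So $\delta$ is unchanged.

**Isotopy.** It suffices to treat the creation of a bigon. Draw $\alpha$ horizontally, with $\beta$ arching over it from $p$ to $p'$, both oriented to the right. Then $\epsilon_p=1$ and $\epsilon_{p'}=-1$.

States with $k_p=k_{p'}=0$ are the old states. Domains between them deform with the curves, without changing any term of (5.1). These states therefore give the old sum.

Now fix all other labels, and let $(k_p,k_{p'})=(i,j)$ with $i+j=k>0$. The two ribbons are parallel, so by (W1) the web is a fixed web divided by $[i]![j]!$. The grading $\lambda$ is constant. The bigon has $\partial_0D=p'-p$ and $e(D)=1/2$, so $\delta=(m+k)(i-j)/4$ up to a constant. Since
$$\kappa^{(m+k)(i-j)/4}\,\theta_i^{-1/4}\theta_j^{1/4}=q^{(i-j)(k-1)/2},$$
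these states contribute a multiple of
$$\sum_{i+j=k}\frac{(-1)^jq^{(i-j)(k-1)/2}}{[i]!\,[j]!}=0 .$$

**Handleslide.** Exchanging $\boldsymbol\alpha$ and $\boldsymbol\beta$ and reversing $\Sigma$ preserves $\epsilon_p$, $\delta$ and the ribbon graph, and reverses the edges. Relations (W1)–(W3) are symmetric in sinks and sources. So it suffices to slide $\alpha_1$ over $\alpha_2$.

After an isotopy, the new curve is the band sum of $\alpha_1$ with a close parallel copy $\tilde\alpha_2$ of $\alpha_2$, along a band that misses $\boldsymbol\beta$. Let $\Pi$ be the union of this band and the thin annulus between $\alpha_2$ and $\tilde\alpha_2$.

States that vanish on $\tilde\alpha_2$ are the old states, with the same webs. A domain between two of them changes by a multiple of $\Pi$. This is a pair of pants whose strip along $\alpha_1$ has been collapsed, so $e(\Pi)=-1$. The points of $\alpha_2$ give $n_{\mathbf k}(\Pi)=m/2$. Hence (5.1) is unchanged, and these states give the old sum.

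It remains to cancel the other states. Cut the annulus at the band to obtain a horizontal strip, with both sides oriented to the right. It is crossed by vertical $\beta$-arcs, numbered from the left, with signs $\epsilon_i$. Let $a_i$ and $b_i$ be the labels at the bottom and top of arc $i$.

Fix all labels outside the strip, the sums $k_i=a_i+b_i$, and the totals $a=\sum a_i$ and $b=\sum b_i$. One total is $m$ and the other is positive, so $a+b>m$. The sign and $\lambda$ are constant on this family of states. Below we drop factors that are constant on the family.

The rectangle between arcs $i$ and $i+1$ lowers $a_i$ and raises $a_{i+1}$ by one. By (5.1) it lowers $\delta$ by $(k_i+k_{i+1})/2$. It follows that, up to a constant,
$$\delta=-\sum_{i<j}b_ia_j-\tfrac12\sum_ia_ib_i .$$
The factors $\theta$ contribute $\prod\rho^{\epsilon_ia_ib_i/2}$.

Expand into $1$-edges. From the two $\alpha$-discs come a bundle of $a$ strands and a bundle of $b$ strands. View them from the bottom side of the strip, with the $a$-bundle starting on the left. They are interleaved by a positive shuffle braid. They then enter the $\beta$-discs in consecutive groups of sizes $k_i$, each group making one quarter turn. Write $W_\pi$ for the value of this web when the shuffle is replaced by a permutation braid $\pi$.

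In the web of our state, the $a$-strands of group $i$ precede its $b$-strands if $\epsilon_i=1$, and follow them if $\epsilon_i=-1$. Let $\pi_0$ be the shuffle in which they precede in every group, so that $\ell(\pi_0)=\sum_{i<j}b_ia_j$. By (W2), each crossing inside a group contributes $\rho$. Since $\rho/\kappa=Q$, the state contributes
$$\kappa^{-\ell(\pi_0)}W_{\pi_0}\prod_i Q^{a_ib_i/2}\frac{[k_i]!}{[a_i]![b_i]!}
=\kappa^{-\ell(\pi_0)}W_{\pi_0}\prod_i\binom{k_i}{a_i}_Q
=\sum_\pi\kappa^{-\ell(\pi)}W_\pi .$$
The last sum runs over the shuffles that send $a_i$ of the $a$-strands to group $i$, for each $i$.

Summing over the family gives the sum over all $(a,b)$-shuffles. By (W2) at the two sources, this is a nonzero multiple of $\sum_{\pi\in\mathfrak S_{a+b}}\kappa^{-\ell(\pi)}W_\pi$. That sum is zero by (W3). ∎

## 6. Proof of Theorem B

By Proposition 5.1 it suffices to treat one diagram. Write $K$ as the closure of a braid $\sigma$ on $n\ge2$ strands.

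### 6.1 The invariant as a planar sum

Let $f$ be a $B$-linear endomorphism of a free module $B\otimes W$ in $\mathcal C_0$. Define $\mathsf t(f)$ as the quantum trace of the endomorphism $(\int\otimes\,\mathrm{id})f(1\otimes\cdot)$ of $W$; compare [BBG]. For $B$-linear maps $f_1,f_2$ between free modules, the diagrams for $\mathsf t(f_1f_2)$ and $\mathsf t(f_2f_1)$ differ by a rotation of the sink $\int\circ\,\mu$. So $\mathsf t$ is invariant under conjugation by even $B$-linear isomorphisms.

Let $f$ be right multiplication by $\mathbf e$ on the last factor of $B^{\otimes n}$, followed by $R(\sigma)$. We compute $\mathsf t(f)$ using two free bases.

First use the isomorphism $\Psi(h\otimes y)=h\cdot(y\otimes1)$, where $y\in B^{\otimes(n-1)}$. The last factor has degree $m$ only when $h$ has degree $m$ and all of it is braided past $y$. Hence
$$\Big(\mathrm{id}\otimes\int\Big)\Psi=x^{m(n-1)}q^{(1-m)\deg}\Big(\int\otimes\,\mathrm{id}\Big).$$
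Using the description of $\phi$ in §5.1, we obtain
$$\mathsf t(f)=x^{-m(n-1)}\,\mathrm{str}\Big(\phi^{\otimes(n-1)}\big(\mathrm{id}\otimes\textstyle\int\big)R(\sigma)(\,\cdot\otimes\mathbf e)\Big).$$
The supertrace is a diagonal entry of the scalar partial trace in (2.3). So $\mathsf t(f)$ is $LG_m(K)$ times a power of $x$.

Now use $\Phi$. By Lemma 2.1, $\mathsf t(f)$ is the value of a planar diagram with one operator $T_x^{\pm1}$ for each crossing. Column $0$ starts with $1$ and ends with $\int$. Columns $1,\dots,n-2$ are closed up around column $0$. Column $n-1$ starts with $\mathbf e$ and ends in degree $0$.

At each crossing, expand by (2.4) and insert (W4) in the incoming $k$-edge. The crossing becomes a source. With the braid pointing north, its four edges have labels
$$(k_{\rm W},k_{\rm N},k_{\rm E},k_{\rm S})=(a,b,c,m-k).$$
By associativity, the merges in each region of the knot diagram combine into one sink. Mark the edge of the knot diagram where strand $n$ is closed. All labels in the two regions next to this edge are $0$.

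In total $m$ units travel from column $n-1$ to column $0$, so $\prod x^{(c-a)/2}$ is constant. Therefore, up to a sign and a monomial, $LG_m(K)$ is the sum of these planar webs, where a crossing of sign $s$ has weight
$$(-1)^{b+k}\Big(x^{(b+k)/2}\,q^{\,b+(a^2+c^2-b^2-k^2)/2}\Big)^{s}.\tag{6.1}$$

### 6.2 The Kauffman diagram

Take the Heegaard diagram of [OS2], with $U_\alpha$ a neighborhood of the planar projection. The $\beta$-curves bound the regions of the projection other than the outer one. At each crossing, an $\alpha$-curve bounds a saddle that separates the two strands. One more $\alpha$-curve is a meridian of the marked edge, flanked by $z$ and $w$. It meets $\boldsymbol\beta$ in a single point $p_0$.

Every state has $k_{p_0}=m$, and this edge contributes $1$. Orient the crossing curves counterclockwise and the $\beta$-curves clockwise, as seen from above. Then the webs $\Gamma_{\mathbf k}$ are exactly the planar webs of §6.1. It remains to compare the weights.

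*The signs.* At the east point of a positive crossing, $\alpha$ points down, $\beta$ points north, and the outward normal points east. So $\epsilon=1$ there. By symmetry, a crossing of sign $s$ has $\epsilon=s$ at its east and west points and $\epsilon=-s$ at its north and south points.

*The grading $\lambda$.* A cycle of $\Gamma$ passes between the two strands at each crossing. Half the signed count of its crossings with $K$ gives $\lambda=\sum s\,(k_{\rm N}-k_{\rm S})/2$, summed over crossings.

*The grading $\delta$.* We claim that
$$\delta(\mathbf k)=\tfrac14\sum_{p\ne p_0}\epsilon_pk_p^2 .\tag{6.2}$$
Call the two points of $\Sigma$ directly above and below a crossing its *poles*. Let $o_v(D)$ be the sum of the multiplicities of $D$ at the poles of the crossing $v$.

Subdivide $\Sigma$ further by the omitted outer curve. Every region becomes a polygon with $4+4j$ corners, where $j$ is the number of poles it contains. Hence $e(D)=-\sum_vo_v(D)$.

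At a point $p$ of the crossing $v$, two opposite quadrants lie in the regions of the poles of $v$. At the east point of a positive crossing these are the upper north and lower south quadrants, and they enter $\partial_0D(p)$ with sign $+$. By symmetry, in all cases
$$-\epsilon_p\,\partial_0D(p)=4n_p(D)-2o_v(D).$$
Let $\partial_0D=\mathbf k'-\mathbf k$. Multiply by $(k_p+k_p')/4$ and sum over $p\neq p_0$:
$$\tfrac14\sum_{p\ne p_0}\epsilon_p(k_p^2-k_p'^2)=\sum_{p\ne p_0}(k_p+k'_p)\,n_p(D)+m\,e(D).$$
Since $2n_{p_0}(D)=n_z(D)+n_w(D)$, the right side is that of (5.1). This proves (6.2).

Finally, $\kappa^{j^2/4}\theta_j^{-1/4}=q^{j^2/2-(m+1)j/4}$. Up to a constant factor, a crossing of sign $s$ therefore has the following weight in (5.2):
$$(-1)^{b+k}\Big(t^{(b+k)/2}\,q^{(a^2+c^2-b^2-k^2)/2+mk-(m+1)(k-b)/2}\Big)^s .$$
We have $mk-(m+1)(k-b)/2=b+(m-1)(b+k)/2$. So this weight is (6.1) with $x=q^{m-1}t$. ∎

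## 7. Proof of Theorem C

### 7.1 A diagram adapted to the fibration

Let $\mathcal F$ be the fiber. Then $S^3$ is the union of $\partial\mathcal F\times D^2$ and $\mathcal F\times[0,1]$, where the ends of the latter are glued by the monodromy. Split $\partial\mathcal F$ into two arcs $I_\pm$, and put
$$U_\alpha=\big(\mathcal F\times[0,\tfrac12]\big)\cup(I_-\times D^2),\qquad U_\beta=\big(\mathcal F\times[\tfrac12,1]\big)\cup(I_+\times D^2).$$
Choose $2g$ arcs $a_i$ with ends on $I_+$, and $2g$ arcs $b_i$ with ends on $I_-$, so that each system cuts $\mathcal F$ into a disc. The discs $a_i\times[0,\frac12]$ and $b_i\times[\frac12,1]$ give a doubly pointed diagram of $K$. Its intersection points lie on the pages $0\sim1$ and $\frac12$.

On page $0\sim1$, take the two systems to be the cocores and the extended cores of a band decomposition. Then $a_i$ meets $b_i$ there in one point $p_i$, and there are no other intersections on that page.

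A state is determined by its labels $\mathbf n$ on page $\frac12$. These must have the same sum $r_i$ on $\alpha_i$ as on $\beta_i$, and then $k_{p_i}=m-r_i$. Let $\mathbf k_0=m\sum p_i$ be the state with $\mathbf n=0$. All edges cross page $\frac12$ in the positive direction, so
$$\lambda(\mathbf k)-\lambda(\mathbf k_0)=|\mathbf n|,$$
the sum of the labels. The weight of $\mathbf k_0$ is a signed monomial. By Theorem B, the lowest coefficient of $LG_m$ in $x$ is therefore a signed power of $Q$. Since $LG_m|_{Q=1}=\Delta_K^m$, for $m\geq2$ we can write
$$LG_m=(\varepsilon x^{-g})^mQ^{\nu(m)}\sum_{j\ge0}c_j(m)x^j,\qquad c_0=1,\quad c_j(m)\in\mathbb Z[Q^{\pm1}].$$

Differentiating (4.1) at $Q=1$ gives
$$\partial_QLG_m=\binom m2\Delta_K^{m-2}\,\partial_QLG_2 .$$
Comparing coefficients of $x^{-gm}$ gives $\nu(m)=\nu\binom m2$, where $\nu=\nu(2)$.

### 7.2 Dependence on $m$

**Lemma 7.1.** *For each $j$ there is $f_j\in\mathbb Q(Q)[A^{\pm1}]$ such that $c_j(m)=f_j(Q^m,Q)$ for all large $m$.*

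*Proof.* For $m\ge j$, the states with $|\mathbf n|=j$ are indexed by a finite set that does not depend on $m$. Fix one such $\mathbf n$. We examine its weight relative to that of $\mathbf k_0$.

Remove the edges labeled $m-r_i$ using (W4). What remains is a labeled ribbon graph of merges and splits that does not depend on $m$. By (W1) and (W3), it is a fixed $\mathbb Q(q)[\kappa^{\pm1}]$-linear combination of framed links colored by $V$. The HOMFLY-PT skein relation evaluates each link by a fixed Laurent polynomial in $q^m$ and $q^{1/m}$ over $\mathbb Q(q)$.

The difference $\mathbf k-\mathbf k_0$ does not depend on $m$, so the domain in (5.1) can be chosen independently of $m$. Hence $\delta(\mathbf k)-\delta(\mathbf k_0)$ is an affine function of $m$ with coefficients in $\frac14\mathbb Z$. Also $\theta_{m-r}=\theta_r$ and $t=q^{1-m}x$. With $v=q^{1/4}$, we conclude that
$$c_j(m)=\sum_{i,l\in\mathbb Z}\gamma_{i,l}(v)\,v^{\,im+l/m},$$
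a finite sum with coefficients $\gamma_{i,l}\in\mathbb Q(v)$ independent of $m$.

For large $m$, the powers $v^{l/m}$ that occur are linearly independent over $\mathbb Q(v)$. Since $c_j(m)\in\mathbb Z[Q^{\pm1}]$, only $l=0$ contributes.

Moreover $Q=v^{-8}$, so $c_j(m)$ is invariant under $v\mapsto\omega v$ whenever $\omega^8=1$. Geometric sequences with distinct ratios are linearly independent over $\mathbb C(v)$. It follows that $\gamma_{i,0}=0$ unless $8\mid i$, and that $\gamma_{i,0}\in\mathbb Q(Q)$. ∎

### 7.3 Conclusion

Define $F_m$ using these $f_j$ and $\nu$.

*Property 1.* The sequence $m\mapsto f_j(Q^m,Q)$ satisfies a linear recurrence with characteristic polynomial of the form $\prod_i(T-Q^i)$. This polynomial has coefficients in $\mathbb Z[Q^{\pm1}]$, and its constant term is a unit. The sequence lies in $\mathbb Z[Q^{\pm1}]$ for large $m$. Running the recurrence backwards shows that it does so for all $m\in\mathbb Z$.

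*Properties 2 and 3.* Divide $F_m(x,e^\hbar)$ and $\widehat{LG}_m$ by $(\varepsilon x^{-g})^m$, and expand in $\hbar$ and $x$. On both sides, the coefficient of $\hbar^kx^j$ is a polynomial in $m$. For $\widehat{LG}_m$ this follows from (4.1), because $\varepsilon x^g\Delta_K$ has constant term $1$. The two polynomials agree for large $m$ by Lemma 7.1, and hence for all $m\in\mathbb Z$. So $F_m(x,e^\hbar)=\widehat{LG}_m$. Now apply Propositions 4.1 and 4.2.

*Property 4.* Fix $m$. The value of $f_j(Q^{m+sN},Q)$ at $Q=\zeta$ is the constant term in $\hbar$ of
$$f_j\big(\zeta^me^{(m+sN)\hbar},\ \zeta e^\hbar\big),$$
which is a polynomial in $s$. At $Q=\zeta$, the ratio of the prefactors of $F_{m+N}$ and $F_m$ does not depend on $m$. So after dividing by the prefactor, the identity
$$F_{m+sN+N}(x,\zeta)=\Delta_K(x^N)\,F_{m+sN}(x,\zeta)$$
is a polynomial identity in $s$ in each degree of $x$. It holds for large $s$ by Theorem A(2), and hence for $s=0$. Taking $m=-1$ and using Theorem A(1) gives the ADO formula. ∎

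**Example.** For the right-handed trefoil, §6.1 gives
$$F_m=x^{-m}\sum_{b\ge0}(-x)^bQ^{\binom b2}\binom mb_Q\prod_{i=0}^{b-1}(1-xQ^i).$$
At $m=1$ this is $x^{-1}-1+x$. At $m=2$ it is the Links–Gould polynomial
$$x^{-2}-(1+Q)x^{-1}+1+2Q-Q(1+Q)x+Q^2x^2 .$$
At $m=-1$ it gives $F_K=-QX^{1/2}\sum_bX^b\prod_{i=0}^{b}(1-XQ^i)$, the known Gukov–Manolescu series of the trefoil.
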